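\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\BB}{\mathbb B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title{Voter Model Perturbations in Two Dimensions\\ and Zero-Sum Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study finite range perturbations of the voter model on $\Z^2$ with any number of types and no mutation. Each such system determines an antisymmetric matrix $A$, which we regard as a zero-sum game. For all $A$ outside a closed set of measure zero, and all sufficiently weak perturbations, we determine exactly which sets of types coexist: they are the sets whose subgame has a fully mixed optimal strategy. In particular the number of coexisting types is always odd. Starting from any translation invariant law in which all types are present, the types outside the support of the optimal strategy die out, and the others persist with densities close to that strategy. The limiting ODE is Hamiltonian and has no attracting interior equilibrium. The stability comes instead from the fluctuations of the particle system, which are amplified by shear and then dissipated. We apply the results to multitype biased voter models and to evolutionary games with any number of strategies. For randomly chosen competition rates, half of the species survive on average.
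\end{abstract}

\section{Introduction and Statement of Results}

Our particle systems have state space $\{1,\dots,k\}^{\Z^2}$, where $k\ge2$ is arbitrary. They are the planar, multitype versions of the voter model perturbations of Cox, Durrett and Perkins \cite{CDP}. Fix a symmetric, irreducible probability kernel $p$ on $\Z^2$ with finite support, $p(0)=0$ and covariance matrix $\sigma^2I$. Put
\[
\xi^i(x)=1\{\xi(x)=i\},\qquad f_i(x,\xi)=\sum_y p(y)\xi^i(x+y).
\]
For small $w>0$, site $x$ adopts type $i\ne\xi(x)$ at rate
\begin{equation}\label{rates}
f_i(x,\xi)+w\,h_i^w(x,\xi)\ge0 .
\end{equation}
We set $h_i^w(x,\xi)=0$ if $\xi(x)=i$. We assume that there is a finite set $\cN$, containing $0$ and the support of $p$, such that
\begin{equation}\label{assume}
\begin{split}
&h_i^w(x,\xi)\text{ is a translation invariant function of the types in }x+\cN,\\
&h_i^w(x,\xi)=0\text{ if type $i$ is absent from }x+\cN,\\
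&\|h_i^w-h_i\|_\infty=O(w^{c})\text{ for some limits $h_i$ and some }c>0.
\end{split}
\end{equation}
The second condition says that there is no mutation. Conditions \eqref{rates} and \eqref{assume} are assumed throughout. No monotonicity is needed.

A set $S$ of types \emph{coexists} if there is a stationary distribution under which, almost surely, each type in $S$ occupies infinitely many sites and no other type is present. A type $j$ \emph{dies out} if almost surely, for every $x$, we have $\xi_t(x)\ne j$ for all large $t$. Our main results, Theorems \ref{thm:exist} and \ref{thm:nonexist} and Corollary \ref{cor:class} in Section \ref{ss:general}, say which sets coexist and which types die out when $w$ is small.

\subsection{The limiting equation}

Start rate one coalescing random walks with step distribution $p$ from the points of $\cN$. Let $\pi_t$ be the partition of $\cN$ that records which of them have met by time $t$. Let $\fa\ge0$ be the potential kernel of $p$, normalized so that $\fa(z)=\log(1+|z|^2)+O(1)$. It vanishes at $0$ and is harmonic elsewhere; see \cite[Chapter 4]{LL}. Put $\kappa_0=\sum_yp(y)\fa(y)>0$.

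\begin{lem}\label{lem:coal}
There are constants $\kappa(J)\ge0$, for $\emptyset\ne J\subsetneq\cN$, such that as $t\to\infty$,
\[
\PP(\pi_t=\{J,\cN\setminus J\})=\frac{\kappa(J)}{\log t}+O\Big(\frac{\log\log t}{\log^2t}\Big),\qquad \PP(|\pi_t|\ge3)=O(\log^{-3}t).
\]
For distinct $y,z\in\cN$ we have $\sum_{J:\,y\in J,\,z\notin J}\kappa(J)=\fa(y-z)$.
\end{lem}

Thus, to leading order, at most two types meet at any one place. The drift in $\xi^i(x)$ caused by the perturbation is $w$ times
\[
g^w_i(x,\xi)=h^w_i(x,\xi)-\xi^i(x)\sum_jh^w_j(x,\xi).
\]
Let $g_i$ be the limit of $g_i^w$, and let $i_Jj$ be the configuration equal to $i$ on $J$ and to $j$ on $\cN\setminus J$. Define $a_{ii}=0$ and
\begin{equation}\label{Adef}
a_{ij}=\sum_J\kappa(J)\,g_i(0,i_Jj),\qquad i\ne j.
\end{equation}
Since $g_i+g_j=0$ at $i_Jj$, the matrix $A=(a_{ij})$ is antisymmetric. We will see that, after rescaling, the local densities are close to a solution of
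\begin{equation}\label{pde}
\frac{\partial u}{\partial t}=\frac{\sigma^2}{2}\Delta u+F(u),\qquad F_i(u)=u_i(Au)_i ,
\end{equation}
with values in the simplex $\Sigma$ of probability vectors in $\R^k$. So whatever the perturbation, the reaction term is the replicator equation of a zero-sum game.

\subsection{ODE results}\label{ss:ode}

By the minimax theorem there is an \emph{optimal strategy}, that is, a $\rho\in\Sigma$ with $(A\rho)_i\le0$ for all $i$. Let $S$ be its support and $A_S$ the corresponding principal submatrix. Since $\rho\cdot A\rho=0$, we have $(A\rho)_i=0$ on $S$. Our first condition is:

\medskip\noindent
(R1) $(A\rho)_j<0$ for $j\notin S$, and the kernel of $A_S$ is one-dimensional.

\medskip
Under (R1), $|S|=2n+1$ is odd. Also $\rho$ is unique. Indeed, if $\rho'$ is optimal, then $0\ge\rho\cdot A\rho'=-\rho'\cdot A\rho\ge0$, which forces $\rho'$ to be supported in $S$ and to lie in the kernel of $A_S$.

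Let $\Sigma_S$ be the face of $\Sigma$ spanned by $S$. In its interior the equation $\dot u=F(u)$ is Hamiltonian \cite{AL}. To see this, fix $i_0\in S$ and use the coordinates $x_i=\log(u_i/\rho_i)-\log(u_{i_0}/\rho_{i_0})$, $i\in S\setminus\{i_0\}$. Then $\dot x=\Omega\nabla H$, where $\Omega_{il}=a_{il}+a_{li_0}+a_{i_0i}$ is antisymmetric and invertible, and
\begin{equation}\label{Hdef}
H=-\sum_{i\in S}\rho_i\log\frac{u_i}{\rho_i}=\log\Big(\rho_{i_0}+\sum_{i\ne i_0}\rho_ie^{x_i}\Big)-\sum_{i\ne i_0}\rho_ix_i .
\end{equation}
The function $H$ has a nondegenerate minimum at $\rho$. Let $\omega_1,\dots,\omega_n>0$ be the frequencies of the linearized equation there. Suppose that
\begin{equation}\label{nonres}
\textstyle\sum_j m_j\omega_j\ne0\quad\text{for all integer vectors with }0<\sum_j|m_j|\le1000 .
\end{equation}
Birkhoff's theorem \cite[Appendix 7]{Ar} then gives analytic symplectic coordinates $z\in\mathbb C^n$ near $\rho$, and a polynomial $\mathsf h$, such that
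\begin{equation}\label{birkhoff}
H=\mathsf h(I)+O(|z|^{1001}),\qquad I_j=|z_j|^2/2 .
\end{equation}
The \emph{twist matrix} $\nabla^2\mathsf h(0)$ describes how the frequencies depend on the amplitudes. Our second condition is:

\medskip\noindent
(R2) Either $|S|=1$, or \eqref{nonres} holds and all principal minors of the twist matrix are nonzero.

\medskip
We call $A$ \emph{regular} if (R1) and (R2) hold.

\begin{prop}\label{prop:generic}
(a) If all principal submatrices of $A$ of even order are invertible, then (R1) holds.

\noindent(b) If (R1) holds and $|S|\le3$, then (R2) holds.

\noindent(c) The regular matrices form an open set whose complement has Lebesgue measure zero.
\end{prop}

Before giving the general results we state what they say in two families of examples.

\subsection{Multitype biased voter models}

Suppose that a site of type $j$ becomes type $i$ at rate $(1+w\gamma_{ij})f_i$. This is the model of Silvertown et al.\ \cite{Si} for competing grasses (see \cite[Example 3.1]{D09}), taken close to the voter model. Here
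\begin{equation}\label{Abiased}
a_{ij}=\kappa_0(\gamma_{ij}-\gamma_{ji}).
\end{equation}
Allesina and Levine \cite{ALe} proposed, on the basis of homogeneously mixing models, that the survivors in a network of pairwise competition are the species used by the optimal strategy of the associated game. The next result establishes this on the lattice.

\begin{thm}\label{thm:random}
Let the $\gamma_{ij}$ be i.i.d.\ with a density. Almost surely the matrix \eqref{Abiased} has a unique optimal strategy, with support $S$, and the following holds for all small $w$. From any translation invariant initial law under which all types are a.s.\ present, the types outside $S$ die out, while $\liminf_{t\to\infty}\PP(\xi_t(x)=i)>0$ for $i\in S$. The set $S$ is uniformly distributed over the subsets of $\{1,\dots,k\}$ of odd size. In particular its mean size is $k/2$.
\end{thm}

\subsection{Evolutionary games}

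Let $G$ be a $k\times k$ payoff matrix, and give site $y$ the fitness $1+w\sum_zp(z)G_{\xi(y),\xi(y+z)}$. In the death-birth dynamics, each site $x$ dies at rate one and copies a site $y$ chosen with probability proportional to $p(y-x)$ times the fitness of $y$. With $\mathsf q=\sum_yp(y)^2$ we will find that
\begin{equation}\label{Agame}
a_{ij}=\frac{\kappa_0}{2}\big[(1+\mathsf q)(G_{ii}-G_{jj})+(1-\mathsf q)(G_{ij}-G_{ji})\big].
\end{equation}
The sign of $a_{ij}$ is the criterion of Tarnita et al.\ \cite{Ta} for $i$ to be favored in a contest with $j$ alone.

\begin{thm}\label{thm:games}
For $G$ outside a closed set of measure zero and for small $w$, a set $S'$ of strategies coexists if and only if $A_{S'}$ has a null vector with all entries positive. For $k\le4$ it is enough that $a_{ij}\ne0$ for all $i\ne j$ and, when $k=4$, that $a_{12}a_{34}-a_{13}a_{24}+a_{14}a_{23}\ne0$.
\end{thm}

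\subsection{General coexistence and extinction results}\label{ss:general}

In the next two theorems $A$ is regular, $\rho$ is its optimal strategy, and $S$ is the support of $\rho$.

\begin{thm}\label{thm:exist}
If $w$ is small enough, then $S$ coexists, and the stationary distribution can be chosen translation invariant.
\end{thm}

Call a configuration \emph{rich} if, for some $D$, infinitely many squares of side $D$ contain every type in $S$. By the Poincar\'e recurrence theorem, a translation invariant law under which the types in $S$ are a.s.\ present is concentrated on rich configurations.

\begin{thm}\label{thm:nonexist}
Let $\delta>0$, and let $w$ be small enough, depending on $\delta$. Suppose that $\xi_0$ is rich, or that it has a stationary distribution under which all types in $S$ are a.s.\ present. Then every type outside $S$ dies out, and
\[
\limsup_{t\to\infty}|\PP(\xi_t(x)=i)-\rho_i|\le\delta\qquad\text{for all $x$ and $i$.}
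\]
\end{thm}

The stationary distribution here need not be translation invariant.

\begin{cor}\label{cor:class}
Suppose that every principal submatrix of $A$ is regular, as is the case outside a closed set of measure zero. For small $w$, a nonempty set $S'$ of types coexists if and only if $A_{S'}$ has a null vector with all entries positive. In particular, no set with an even number of types coexists.
\end{cor}

\begin{proof}
The process restricted to the types in $S'$ satisfies our assumptions, with matrix $A_{S'}$. If $A_{S'}$ has a positive null vector, a multiple of it is the optimal strategy, and Theorem \ref{thm:exist} applies. Otherwise the optimal strategy omits some type of $S'$. By Theorem \ref{thm:nonexist}, that type is absent from any stationary distribution in which the others are a.s.\ present.
\end{proof}

We do not prove that the stationary distribution in Theorem \ref{thm:exist} is unique, and we say nothing about matrices that are not regular.

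Here is the idea of the proof. Spatially constant solutions of \eqref{pde} in $\Sigma_S$ conserve $H$, while spatial variation dissipates it. On the time scale of \eqref{pde}, the particle system adds a noise of variance about $\eta=1/\log(1/w)$ and a bias of about the same size, whose sign we do not know. Left alone, this bias could push the oscillations to the boundary of $\Sigma_S$. However, the noise gives different places slightly different amplitudes. By (R2) they then oscillate at different frequencies, so their phases separate linearly in time. Over a time $K$ this produces a dissipation of nearly $K^2\eta$, which beats the accumulated bias $K\eta$. The same shear acts on a deterministic gradient of amplitude, and this makes a region with densities near $\rho$ expand.

Section \ref{sec:fluct} estimates the noise and the bias. Section \ref{sec:det} treats the deterministic equations. The main step is Section \ref{sec:spread}, where the two effects of shear are combined in a barrier argument. Section \ref{sec:block} removes the types outside $S$ and sets up a block construction, and Section \ref{sec:proofs} completes the proofs.

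\subsection{Application to the examples}

\begin{proof}[Proof of Theorem \ref{thm:random}]
We have
\[
g_i(0,\xi)=\sum_yp(y)\sum_{j\ne i}\big[\gamma_{ij}\xi^j(0)\xi^i(y)-\gamma_{ji}\xi^i(0)\xi^j(y)\big],
\]
so \eqref{Abiased} follows from the last assertion of Lemma \ref{lem:coal}. The matrix $A$ is a.s.\ regular, and Theorem \ref{thm:nonexist} applies. The law of $S$ is known \cite{Br}, and we recall the argument. The law of $A$ is invariant under $A\mapsto\mathsf DA\mathsf D$ for diagonal matrices $\mathsf D$ with entries $\pm1$. Fix $S'$ of odd size. Almost surely the kernel of $A_{S'}$ is spanned by a vector $y$ with no zero entry, and $(Ay)_j\ne0$ for $j\notin S'$. Exactly two of the $2^k$ choices of $\mathsf D$ then give an optimal strategy with support $S'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:games}]
Let $v_1,v_2,v_3$ be independent with law $p$. Expanding the rates in $w$ verifies \eqref{assume} and gives
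\[
g_i(0,\xi)=E\big[(\xi^i(v_2)-\xi^i(v_1))\,G_{\xi(v_2),\xi(v_2+v_3)}\big].
\]
By Lemma \ref{lem:coal}, the total weight of the sets $J$ that contain $x$ but neither $y$ nor $z$ is $\frac12[\fa(x-y)+\fa(x-z)-\fa(y-z)]$. Since $\fa$ is harmonic off $0$,
\[
E\fa(v_1)=E\fa(v_1+v_2)=\kappa_0,\qquad E\fa(v_1+v_2+v_3)=(1+\mathsf q)\kappa_0 .
\]
So separating $v_1$ from $v_2$ and $v_2+v_3$ has mean weight $(1+\mathsf q)\kappa_0/2$, and separating $v_2$ from $v_1$ and $v_2+v_3$ has mean weight $(1-\mathsf q)\kappa_0/2$. This is \eqref{Agame}. The linear map $G\mapsto A$ is onto, so Corollary \ref{cor:class} and Proposition \ref{prop:generic} give the result.
\end{proof}

\subsection{Comparison with earlier work}

The results of \cite{CDP} concern two types in $d\ge3$, and rely on solutions of the PDE being attracted away from the boundary. Durrett \cite{D14} used that method for games with three strategies in $d\ge3$. He proved coexistence when there is a suitable convex Lyapunov function, and left open the cyclic and bistable cases and the question of when strategies die out. The results above answer the planar versions of these questions for generic games with any number of strategies. The cyclic model far from the voter model, which is the subject of \cite[Problem 7]{D09}, is not covered.

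The planar results we know of concern two types. Durrett and Z\"ahle \cite{DZ} treated a weakly biased voter model, with the logarithmic scaling that we use. The Lotka--Volterra model was studied in \cite{CP} and \cite{CMP}. The latter proves coexistence of two types in a thin region where our matrix $A$ vanishes, so some condition on $A$ is needed in Corollary \ref{cor:class}. In $d\ge3$, two types coexist on an open set of perturbations \cite{CDP}, so the parity rule is special to the plane.

The odd size of the support of a generic optimal strategy goes back to Kaplansky \cite{Ka}. The idea that noise and amplitude dependent frequencies stabilize neutral cycles was proposed, with heuristic arguments and simulations, by Abta, Schiffer and Shnerb \cite{ASS}.

\section{Construction, Duality and Fluctuations}\label{sec:fluct}

\subsection{Coalescing walks}

\begin{proof}[Proof of Lemma \ref{lem:coal}]
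By \cite[Proposition 1.3]{CMP}, three independent walks started at distinct points have no collision up to time $t$ with probability $O(\log^{-3}t)$. This gives the bound on $\PP(|\pi_t|\ge3)$.

Fix $y\in J$ and $z\in\cN\setminus J$, and let $Z_t$ be the difference of the coalescing walks started at $y$ and $z$. Then $\fa(Z_t)$ is a martingale, with $L^2$ norm $O(\log t)$. By the local central limit theorem, outside an event of probability $O(\log^{-10}t)$, either $Z_t=0$ or $\fa(Z_t)=\log t+O(\log\log t)$. Hence
\[
m(t):=\EE\big[\fa(Z_t);\pi_t=\{J,\cN\setminus J\}\big]=(\log t+O(\log\log t))\,\PP(\pi_t=\{J,\cN\setminus J\})+O(\log^{-4}t).
\]
For $t'>t$ the martingale property gives
\[
0\le m(t')-m(t)\le\EE[\fa(Z_t);|\pi_t|\ge3]=O(\log^{-2}t).
\]
So $m(t)$ is within $O(\log^{-2}t)$ of a limit $\kappa(J)$, which proves the first formula. The last assertion follows by summing over $J$, since $\EE\fa(Z_t)=\fa(y-z)$.
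\end{proof}

\subsection{Construction and notation}

Put
\[
\eta=\frac1{\log(1/w)},\qquad N=\frac1{w\eta},\qquad\vep=N^{-1/2},\qquad\tau=\eta^{10}.
\]
From now on the process lives on $\vep\Z^2$, and time is speeded up by the factor $N$. We identify type $i$ with the $i$th vertex of $\Sigma$. Let $\BB(x,R)$ be the set of sites within distance $R$ of $x$.

Give each site a Poisson clock of rate $2N$. To each ring attach a step $y$, which is $0$ with probability $1/2$ and otherwise has law $p$. Independently, declare the ring \emph{special} with probability $c_*w$. At an ordinary ring, $x$ copies $x+\vep y$. At a special ring, it adopts type $i\ne\xi(x)$ with probability $\frac12(f_i+h_i^w/c_*)$. If the constant $c_*$ is large these are probabilities, since $h_i^w\ge0$ whenever $f_i=0$. This produces the rates \eqref{rates} multiplied by $N$. Let $\cF_t$ be the associated filtration.

Let $B_t$ be the random walk that makes $\vep p$-steps at rate $N$. Write $\cL$, $p_t(x,y)$ and $P_t$ for its generator, kernel and semigroup, and $\bP$, $\bE$ for its law and expectation. For $t\ge\eta^{50}$ we have the standard bounds \cite[Chapter 2]{LL}
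\begin{equation}\label{heat}
p_t(x,y)\le\frac C{Nt},\qquad\sum_y|p_t(x,y)-p_t(x',y)|\le\frac{C|x-x'|}{\sqrt t},
\end{equation}
and $p_t(x,y)\ge c/(Nt)$ if $|x-y|\le3\sqrt t$. Also $\bE e^{\theta\cdot(B_t-B_0)}\le e^{C|\theta|^2t}$ for bounded $\theta$. Constants $c,C$ never depend on $w$ or on the initial state. There are martingales $M(x)$, with no common jumps, such that
\begin{equation}\label{sde}
d\xi_t(x)=\cL\xi_t(x)\,dt+\eta^{-1}g^w(x,\xi_t)\,dt+dM_t(x).
\end{equation}
Our density field is
\[
U_t=P_\tau\xi_t .
\]
By \eqref{heat} it is Lipschitz in space with constant $C\eta^{-5}$. Let $\cR_t$ be the solution operator of $\partial_tu=\cL u+F(u)$, and let $\phi_t$ be the flow of $\dot u=F(u)$. Both preserve $\Sigma$, and
\begin{equation}\label{lip}
|\cR_tu-\cR_tu'|\le e^{Ct}P_t|u-u'| .
\end{equation}

An event holds \emph{with high probability} (w.h.p.) if, for every $m$, it fails with probability at most $\eta^m$ once $w$ is small. We write $X\prec b$ if, for every $m$ and $\delta>0$, $\|X\|_{L^m}\le\eta^{-\delta}b$ once $w$ is small. Both notions are uniform in the initial state and in all other parameters. If $X\prec b$, then $|X|\le\eta^{-\delta}b$ w.h.p. We will often intersect a number of such events that is polynomial in $1/\eta$.

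\subsection{Local equilibrium}

\begin{lem}\label{lem:local}
Let $\gamma(x,\xi)$ be a translation invariant function of the types in $x+\vep\cN$, bounded by a constant. Suppose it vanishes when these types are all equal, and also when none of them is $i$. Put
\[
\bar\gamma(u)=\sum_{j\ne i}u_iu_j\sum_J\kappa(J)\gamma(0,i_Jj).
\]
For $\eta^{40}\le s\le\eta^4$ there is a function $q_s\ge0$ with $\sum_zq_s(z)e^{|z|}\le C\eta\log(1/\eta)$ such that, for all $\xi_0$ and $x$,
\[
\big|\eta^{-1}\EE\gamma(x,\xi_s)-\bar\gamma(P_s\xi_0(x))\big|\le\sum_zq_s(z)\,\xi_0^i(x+z).
\]
\end{lem}

\begin{proof}
Take $x=0$. Start particles at the sites of $\vep\cN$ at time $s$, and run them backwards along the steps attached to the rings. These are coalescing copies of $B$. When a particle at $z$ meets a special ring, also start new particles at all sites of $z+\vep\cN$. Type $i$ can appear in $\vep\cN$ at time $s$ only if some particle ends on a site of type $i$.

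The particles are dominated by a branching random walk with branching rate $O(1/\eta)$. So the expected sum of $e^{|z|}$ over their final positions $z$, on the event that a special ring is met, is $O(s/\eta)=O(\eta^3)$. At the cost of an error of the stated form, we may therefore give each site of $\vep\cN$ the type found in $\xi_0$ at the end of its coalescing walk.

Let $\mu_1$ be the joint law of the partition and the endpoints at time $s$, restricted to partitions with at least two blocks. Let $\mu_2$ give mass $\eta\kappa(J)$ to each partition $\{J,\cN\setminus J\}$, with two independent endpoints of law $p_s(0,\cdot)$. We claim that
\begin{equation}\label{tv}
\|\mu_1-\mu_2\|_{TV}\le C\eta^2\log(1/\eta).
\end{equation}
Put $s'=\eta^{10}s$. Both $\log(Ns)$ and $\log(Ns')$ equal $\eta^{-1}+O(\log(1/\eta))$. By Lemma \ref{lem:coal}, at either time the partition $\{J,\cN\setminus J\}$ has probability $\eta\kappa(J)+O(\eta^2\log(1/\eta))$, and three or more blocks have probability $O(\eta^3)$. It follows that the event of having two blocks at time $s'$ which meet before time $s$ has probability $O(\eta^2\log(1/\eta))$. Up to this error the two walks move independently after time $s'$. At time $s'$ they are within $\eta^3\sqrt s$ of the origin, except with probability $O(\eta^4)$. The second bound in \eqref{heat} now gives \eqref{tv}.

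Under $\mu_2$ the mean of $\gamma$ is $\eta\bar\gamma(P_s\xi_0(0))$. Moreover $|\gamma|$ is at most a constant times the number of endpoints of type $i$. So the remaining error has the stated form, with $q_s$ a multiple of $\eta^{-1}$ times the sum of the endpoint marginals of $|\mu_1-\mu_2|$. The weight $e^{|z|}$ is harmless, since $\bE[e^{|B_s|};|B_s|>1]=O(s)$.
\end{proof}

For $\gamma=g_i^w$ we have $\bar\gamma(u)=F_i(u)+O(w^cu_i)$. Thus the lemma holds in this case with $F_i$ in place of $\bar\gamma$.

\subsection{One step of the particle system}

If $Y_t$ is adapted and $|Y_t|\le b$, then for $s\le t\le1$,
\begin{equation}\label{avg}
\int_s^t\big(Y_{t'}-\EE(Y_{t'}|\cF_{t'-s})\big)\,dt'\prec b\sqrt s .
\end{equation}
Indeed, along each progression $t'=t_0+js$ the integrand is a sequence of at most $1/s$ bounded martingale differences. Apply Azuma's inequality and integrate over $t_0$.

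For $\varphi:\vep\Z^2\to\R^k$ put $\|\varphi\|_1=\sum_y|\varphi(y)|$ and $\|\varphi\|_2^2=N\sum_y|\varphi(y)|^2$.

\begin{lem}\label{lem:mart}
For deterministic $\varphi_s$ and $t\le1$,
\[
\int_0^t\sum_y\varphi_s(y)\cdot dM_s(y)\prec\Big(\eta\int_0^t\|\varphi_s\|_2^2\,ds+\eta^{20}\sup_s\|\varphi_s\|_2^2\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $\iota(y,\xi)$ be the indicator that $\xi$ is not constant on $y+\vep\cN$. The predictable quadratic variation is at most $C\int_0^tN\sum_y|\varphi_s(y)|^2\iota(y,\xi_s)\,ds$. Lemma \ref{lem:local} gives $\EE(\iota(y,\xi_s)|\cF_{s-\eta^{40}})\le C\eta$. So by \eqref{avg} this variation is $\prec$ the quantity in parentheses. The jumps are at most $C\vep\sup_s\|\varphi_s\|_2$. The Burkholder--Rosenthal inequality completes the proof.
\end{proof}

In part (c) of the next result, $K$ is a fixed positive power of $1/\eta$ with $K\le\eta^{-1/2}$, and $e$ is a coordinate unit vector. For $K\le j\le2K$ we put
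\begin{equation}\label{phij}
\varphi_j(y)=\frac{\sqrt K}{j}\,((y-x)\cdot e)\,p_j(x,y).
\end{equation}
By \eqref{heat}, $\|\varphi_j\|_1\le C$, $\sup|\varphi_j|\le C/(NK)$ and $\|\varphi_j\|_2^2\le C/K$.

\begin{prop}\label{prop:step}
Let $\xi_0$ be deterministic, and put $\zeta=U_1-\EE U_1$.

\noindent(a) $U_t(x)-\cR_tU_0(x)\prec\sqrt\eta$ for $t\le1$, and $\EE U_1(x)-\cR_1U_0(x)\prec\eta$.

\noindent(b) $\sum_y\varphi(y)\cdot\zeta(y)\prec\sqrt\eta\,\|\varphi\|_2+\eta\|\varphi\|_1$ for every deterministic $\varphi$.

\noindent(c) Fix $c_0>0$. Suppose that $\alpha\in\R^k$ has $|\alpha|\le1$, and that there are types $i,i'$ with $\alpha_i-\alpha_{i'}\ge c_0$ and $U_0^i,U_0^{i'}\ge c_0$ on $\BB(x,K)$. Then $\sum_y\varphi_j(y)\,\alpha\cdot\zeta(y)$ has variance at least $c\eta/K$.
\end{prop}

\begin{proof}
By \eqref{sde},
\[
U_t=P_tU_0+\eta^{-1}\int_0^tP_{t-s+\tau}\,g^w(\cdot,\xi_s)\,ds+\mathcal M_t,\qquad\mathcal M_t=\int_0^tP_{t-s+\tau}\,dM_s .
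\]
We have $\|p_{t-s+\tau}(x,\cdot)\|_2^2\le C/(t-s+\tau)$, so Lemma \ref{lem:mart} gives $\mathcal M_t(x)\prec\sqrt\eta$. In the drift, discard the times $s\le\tau$, and use \eqref{avg} to replace the integrand by its conditional expectation given $\cF_{s-\tau}$. This costs $\eta^{-1}\sqrt\tau=\eta^4$. By Lemma \ref{lem:local},
\[
\eta^{-1}\EE(g^w(y,\xi_s)|\cF_{s-\tau})=F(U_{s-\tau}(y))+O(\eta\log(1/\eta)).
\]
After a change of variable we obtain
\begin{equation}\label{mild}
U_t=P_tU_0+\int_0^tP_{t-s}F(U_s)\,ds+\mathcal M_t+\mathcal E_t,\qquad\mathcal E_t(x)\prec\eta .
\end{equation}
Gronwall's inequality, applied to $\sup_x\|U_t(x)-\cR_tU_0(x)\|_{L^m}$, gives the first part of (a).

Let $\Gamma_{t,s}$ be the propagator of the linear equation $\partial_tv=\cL v+DF(\cR_tU_0)v$. By the Feynman--Kac formula, for $s\le t\le 1$,
\begin{equation}\label{FK}
|\Gamma_{t,s}(x,y)-p_{t-s}(x,y)\mathrm{Id}|\le C(t-s)\,p_{t-s}(x,y).
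\end{equation}
Put $\mathcal W_t=\int_0^t\Gamma_{t,s}P_\tau\,dM_s$. Since $F$ is quadratic, \eqref{mild} and another use of Gronwall's inequality give $U_1-\cR_1U_0-\mathcal W_1\prec\eta$ at each site. As $\EE\mathcal W_1=0$, this proves the second part of (a), and shows that $\zeta-\mathcal W_1\prec\eta$. Now
\[
\sum_y\varphi(y)\cdot\mathcal W_1(y)=\int_0^1\sum_y\varphi^s(y)\cdot dM_s(y),\qquad\varphi^s=P_\tau\Gamma_{1,s}^*\varphi,
\]
and $\|\varphi^s\|_2\le C\|\varphi\|_2$ by \eqref{FK}. So (b) follows from Lemma \ref{lem:mart}.

For (c) take $\varphi=\varphi_j\alpha$, and consider the disc of radius $\sqrt K$ about $x+2\sqrt Ke$. On this disc, for $t\le2$,
\[
P_t\varphi_j(y)=\frac{\sqrt K}{j+t}((y-x)\cdot e)\,p_{j+t}(x,y)\ge\frac c{NK}.
\]
By \eqref{FK} there is a constant $c_1>0$ such that $\varphi^s_i-\varphi^s_{i'}\ge c/(NK)$ on the disc for $s\in[1-c_1,1]$. The disc contains at least $cNK$ sites. Each of them flips from $i'$ to $i$ at rate at least $\frac N2\xi_s^{i'}(y)f_i(y,\xi_s)$. By Lemma \ref{lem:local}, the mean of this rate is
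\[
\tfrac12N\eta\big(\kappa_0\EE[U^i_{s-\tau}(y)U^{i'}_{s-\tau}(y)]+o(1)\big)\ge cN\eta ,
\]
where we used (a) and $(\cR_tu)^i\ge e^{-Ct}P_tu^i$. So the stochastic integral has variance at least $c\eta/K$. Replacing $\mathcal W_1$ by $\zeta$ makes an error $\prec\eta$, which is negligible.
\end{proof}

\section{The Deterministic Equations}\label{sec:det}

\subsection{Regular matrices}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
(a) The matrix $A_S$ is singular, so $|S|$ is odd and $A_S$ has rank $|S|-1$. If $(A\rho)_j=0$ for some $j\notin S$, then $\rho$ is a null vector of $A_{S\cup\{j\}}$, which has even order. This is a contradiction.

(b) With one degree of freedom, \eqref{nonres} is automatic. If $\mathsf h(I)=\omega I+\frac12\mathsf bI^2+\cdots$, then Laplace's method gives
\begin{equation}\label{laplace}
\int e^{-sH}dx=\frac cs\Big(1-\frac{\mathsf b}{\omega^2s}+O(s^{-2})\Big),\qquad s\to\infty .
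\end{equation}
For \eqref{Hdef} this is a Dirichlet integral, equal to $\prod_i\rho_i^{-s\rho_i}\prod_i\Gamma(s\rho_i)/\Gamma(s)$. Stirling's formula gives $-\mathsf b/\omega^2=(\sum_i\rho_i^{-1}-1)/12>0$. For later use, consider also $H=\sum_{i=1}^2(e^{x_i}-1-x_i)$. The integral is then $(e^ss^{-s}\Gamma(s))^2$, so $-\mathsf b/\omega^2=1/6$.

(c) Openness is clear, because an antisymmetric matrix of odd order remains singular under perturbation and all the other conditions are strict. By (a) and (b) it remains to show that (R2) holds almost everywhere when $|S|=2n+1\ge5$.

The pair $(\rho,\Omega)$ gives smooth coordinates for $A_S$, with $\Omega$ ranging over the invertible antisymmetric matrices. Let $\mathsf C=\nabla^2H(0)$ and $\mathsf J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and write
\[
\Omega=\mathsf C^{-1/2}\,O\,\mathrm{diag}(\omega_1\mathsf J,\dots,\omega_n\mathsf J)\,O^T\,\mathsf C^{-1/2}
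\]
with $O$ orthogonal and $\omega\in(0,\infty)^n$. The map $(\rho,O,\omega)\mapsto(\rho,\Omega)$ is a submersion where the $\omega_j$ are distinct. Its domain has two components, distinguished by the sign of the Pfaffian of $\Omega$. Condition \eqref{nonres} fails only on a null set. The construction of the normal form shows that each principal minor of the twist matrix, multiplied by a suitable product of linear forms $\sum m_j\omega_j$, is real analytic in $(\rho,O,\omega)$. So it is enough to find one point satisfying (R2) in each component.

Choose $\omega$ satisfying \eqref{nonres}. Let $\rho_i=\delta$ for $i\ne i_0$, and let $\delta\Omega=\mathrm{diag}(\pm\omega_1\mathsf J,\omega_2\mathsf J,\dots,\omega_n\mathsf J)$. The equation is $\dot x=(\delta\Omega)\nabla(H/\delta)$. As $\delta\to0$, $H/\delta$ converges to $\sum_i(e^{x_i}-1-x_i)$, together with all its derivatives. The limit consists of $n$ uncoupled oscillators of the second kind treated in (b). Its twist matrix is therefore diagonal and invertible. Hence (R2) holds for small $\delta$, for either choice of sign.
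\end{proof}

From now on $A$ is regular. Put
\[
V(u)=\prod_{i\in S}(u_i/\rho_i)^{\rho_i/2},\qquad \mathsf o(u)=\sum_{j\notin S}u_j .
\]
Then $0\le V\le1$, with $V=1$ only at $\rho$, and $V=e^{-H/2}$ on $\Sigma_S$. Near $\rho$, the quantity $1-V(u)$ is comparable to $|u-\rho|^2+\mathsf o(u)$. Direct differentiation and (R1) give
\begin{equation}\label{Vprops}
\nabla V\cdot F=-\tfrac12V\,u\cdot A\rho\ge cV\mathsf o,\qquad\nabla^2V(z,z)\le-\tfrac14V\sum_{i\in S}\rho_i\frac{z_i^2}{u_i^2}.
\end{equation}
In particular $V$ is concave. Let $u\mapsto\hat u$ be the linear map that moves all the mass outside $S$ to the coordinate $i_0$. It maps $\Sigma$ onto $\Sigma_S$.

\subsection{Shear}

Here $D\phi_m(y)$ denotes the derivative of the flow within $\Sigma_S$.

\begin{lem}\label{lem:shear}
Suppose $|S|\ge3$. Let $K$ be a large integer and $r=K^{-1/100}$. Let $y\in\Sigma_S$ satisfy $V(y)\ge1-3r^2$, and let $0\le m\le K$.

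\noindent(a) $\|D\phi_m(y)\|\le C(1+mr^2)$.

\noindent(b) If also $V(y)\le1-r^2/2$, then $\|D\phi_m(y)\|\ge cmr^2$.

\noindent(c) $\sum_{m=0}^K|D\phi_m(y)Z|^2\ge cK^2(\nabla V(y)\cdot Z)^2$ for every $Z$ tangent to $\Sigma_S$.
\end{lem}

\begin{proof}
Use the coordinates \eqref{birkhoff}. We have $|z|\le Cr$, and in (b) also $|z|\ge cr$. The flow of $\mathsf h(I)$ rotates $z_j$ with angular velocity $\partial_j\mathsf h(I)$. Up to these rotations, its derivative at time $m$ sends $\delta z$ to the vector with coordinates
\begin{equation}\label{linflow}
\delta z_j+\mathrm i\,mz_j\,(\nabla^2\mathsf h(I)\,\delta I)_j,\qquad\text{where }\delta I_l=\mathrm{Re}(\bar z_l\,\delta z_l).
\end{equation}
This map has norm at most $C(1+mr^2)\le CK$. The remainder in \eqref{birkhoff} changes the vector field by $O(K^{-10})$ and its derivative by $O(K^{-9})$. By variation of constants, up to time $K$ it changes the orbits by $O(K^{-8})$ and the derivative of the flow by $O(K^{-5})$. It is therefore enough to consider \eqref{linflow}, for which (a) is clear.

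For (b), choose $j$ with $|z_j|\ge cr$, and let $\delta z_j=z_j/|z_j|$ be the only nonzero coordinate of $\delta z$. By (R2), $\partial_j^2\mathsf h$ is bounded away from zero, and (b) follows.

For (c), let $KQ^2$ be the left-hand side. By \eqref{linflow}, $|\delta z|\le CQ$ and $K|z_j|\,|(\nabla^2\mathsf h\,\delta I)_j|\le CQ$ for each $j$. Let $J=\{j:|z_j|\ge K^{-1/2}\}$. Then
\[
|\delta I_j|\le CK^{-1/2}Q\ \text{ for }j\notin J,\qquad|(\nabla^2\mathsf h\,\delta I)_j|\le CK^{-1/2}Q\ \text{ for }j\in J .
\]
By (R2), the $J\times J$ block of $\nabla^2\mathsf h$ has a bounded inverse. So $|\delta I|\le CK^{-1/2}Q$. Finally, $|\nabla V\cdot Z|\le C|\delta I|+CK^{-9}|\delta z|$.
\end{proof}

\subsection{Dissipation}

For $u:\vep\Z^2\to\Sigma$ define
\[
D[u]=P_1|\hat u|^2-|P_1\hat u|^2+P_1\mathsf o(u),\qquad\cG[u]=V(\cR_1u)-P_1V(u).
\]

\begin{lem}\label{lem:diss}
(a) $|\cR_1u-\phi_1(P_1\hat u)|\le CD[u]$.

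\noindent(b) $\cG[u]\ge0$, and $\cG[u](x)\ge cD[u](x)$ whenever $V(\cR_1u(x))\ge1/2$.
\end{lem}

\begin{proof}
Start $B$ at $x$, and write $u_t=\cR_tu$, $D=D[u](x)$ and $\cG=\cG[u](x)$.

(a) Let $\bar u_t=\phi_t(P_1\hat u(x))$, which is a spatially constant solution. By \eqref{lip}, $\bE|u_t(B_{1-t})-\bar u_t|^2\le CD$ for $t\le1$. Hence $m_t=\bE u_t(B_{1-t})$ satisfies
\[
\dot m_t=\bE F(u_t(B_{1-t}))=F(m_t)+O(D),\qquad m_0=\bar u_0+O(D).
\]
Since $m_1=u_1(x)$, Gronwall's inequality gives (a).

(b) We may assume that no coordinate $u^i$ with $i\in S$ vanishes identically, since otherwise $V$ vanishes along the solution. These coordinates are then positive for $t>0$. The process $Y_s=u_{1-s}(B_s)$ satisfies $dY=-F(Y)\,ds+dM'$ for a martingale $M'$. By It\^o's formula and \eqref{Vprops},
\[
V(Y_s)=V(Y_0)+\int_0^s\nabla V(Y_{-})\cdot dM'-\mathsf A_s ,
\]
with $\mathsf A$ increasing. So $V(Y)$ is a supermartingale, and $\cG=V(Y_0)-\bE V(Y_1)\ge0$.

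Now suppose $V(Y_0)\ge1/2$, and let $\varsigma=1\wedge\inf\{s:V(Y_s)<1/4\}$. Suppose $V(y)\ge1/4$ and $y'\in\Sigma$. By concavity, $V\ge1/8$ on the first half of the segment from $y$ to $y'$. So \eqref{Vprops} gives
\[
V(y)+\nabla V(y)\cdot(y'-y)-V(y')\ge c|y'_S-y_S|^2,
\]
where the subscript denotes the coordinates in $S$. It follows that
\begin{equation}\label{gain}
c\,\bE\Big([M'_S]_\varsigma+\int_0^\varsigma\mathsf o(Y_s)\,ds\Big)\le\bE\mathsf A_\varsigma\le\cG .
\end{equation}
Up to time $\varsigma$ the stochastic integral has second moment at most $C\cG$. The inequalities of Chebyshev and Markov therefore give $\bP(\varsigma<1)\le C\cG$.

On $\Sigma$, $\hat y$ is an affine function of $y_S$, and $\widehat{F(y)}=F(\hat y)+O(\mathsf o(y))$. So \eqref{gain} and the inequalities of Doob and Gronwall give
\[
\bE\sup_{s\le\varsigma}|\hat Y_s-\phi_{-s}(\hat Y_0)|^2\le C\cG .
\]
Hence $\hat Y_1=\hat u(B_1)$ has variance at most $C\cG$. Finally, $e^{-Cs}\mathsf o(Y_s)$ is a supermartingale, so
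\[
\bE\mathsf o(Y_1)\le C\,\bE\int_0^1\mathsf o(Y_s)\,ds\le C\,\bE\int_0^\varsigma\mathsf o(Y_s)\,ds+C\,\bP(\varsigma<1)\le C\cG .\qedhere
\]
\end{proof}

\section{Spreading of the Equilibrium}\label{sec:spread}

Fix the parameters
\begin{gather*}
b=\min_{i\in S}\rho_i/5,\qquad K=\lceil\eta^{-b/100}\rceil,\qquad r=K^{-1/100},\qquad\mu=K^{-1/10},\\
v=1-r^2,\qquad L=\eta^{-1/2},\qquad T=\lceil11L^2\rceil .
\end{gather*}
Since $r$ is essentially a positive power of $\eta$, $X\prec a$ implies $|X|\le a/r$ w.h.p. We say that a configuration $\xi$ is \emph{good at $x$} if $V(P_\tau\xi)\ge v$ on $\BB(x,L)$.

\begin{prop}\label{prop:spread}
If $\xi_0$ is good at $0$, then w.h.p.\ $V(U_n)\ge v+\mu/2$ on $\BB(0,3L)$ for all integers $n\in[T,2T]$.
\end{prop}

\subsection{Removing the martingale part}

The noise in one step is much larger than the drift we wish to detect. We therefore begin by subtracting a stochastic convolution, as in \cite{DD}. Let $\zeta_n=U_n-\EE(U_n|\cF_{n-1})$. Let $\vartheta$ be a Lipschitz function on $\Sigma$ that equals $\nabla V$ on $\{V\ge1/4\}$. Define
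\[
X_0=0,\qquad X_{n+1}=P_1X_n+\vartheta(\cR_1U_n)\cdot\zeta_{n+1},\qquad\tilde V_n=V(U_n)-X_n .
\]
Then $X_n(x)$ is a sum of martingale differences. By Proposition \ref{prop:step} and \eqref{heat}, the difference that was created $j$ steps earlier is $\prec\sqrt{\eta/(1+j)}+\eta$. Burkholder's inequality gives $X_n(x)\prec\sqrt\eta$ for $n\le2T$.

For $n\le2T$ the fields $\zeta_n$, $X_n$ and $\tilde V_n$ are bounded by $C/\eta$, and $U_n$, $\zeta_n$ and $X_n$ are $\eta^{-10}$-Lipschitz. Fix a net in $\BB(0,6L)$ with mesh $\eta^{20}$ and polynomially many points. A union bound over the net shows that w.h.p.
\begin{equation}\label{small}
|\zeta_n(x)|+|X_n(x)|\le\sqrt\eta/r\qquad\text{for all }n\le2T,\ |x|\le6L .
\end{equation}
We work on this event. By Proposition \ref{prop:step}(a), $U_{n+1}=\cR_1U_n+\zeta_{n+1}+O(\eta/r)$. The function $V$ is H\"older continuous with exponent $\min_{i\in S}\rho_i/2$, and smooth where it is positive. So Lemma \ref{lem:diss}(b) gives, on $\BB(0,6L)$,
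\begin{align}
\tilde V_{n+1}&\ge P_1\tilde V_n-\eta^b&&\text{always},\label{crude}\\
\tilde V_{n+1}&\ge P_1\tilde V_n+cD[U_n]-C\eta/r^2&&\text{wherever }P_1V(U_n)\ge1/2.\label{fine}
\end{align}
The walk $B$ moves a distance $K$ before time $2K$ with probability at most $Ce^{-cK}$, which is smaller than any power of $\eta$. The resulting errors will be absorbed without further comment.

\subsection{Noise creates gradients}

Fix a site $x$, an integer $n\ge2K$ and a coordinate unit vector $e$. Put $n_0=n-2K$. Start $B$ at $x$, independently of the particle system, and let $\chi=(B_K-x)\cdot e/\sqrt K$. For $0\le m\le K$ define
\begin{gather*}
Y_m=U_{n_0+m}(B_{2K-m}),\qquad y_m=\bE\hat Y_m,\qquad Z_m=\bE[\chi\hat Y_m],\\
W_m=\bE[\chi\,\hat\zeta_{n_0+m}(B_{2K-m})].
\end{gather*}
Thus $y_m$ is a local average of the density, and $Z_m$ is $\sqrt K$ times a smoothed gradient. The increments of $B$ are exchangeable, so $W_m=\sum_y\varphi_{2K-m}(y)\hat\zeta_{n_0+m}(y)$, with $\varphi_j$ as in \eqref{phij}. The $W_m$ are martingale differences, and by Proposition \ref{prop:step}(b) each is conditionally $\prec\sqrt{\eta/K}$. Put
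\[
\Phi_{m,j}=D\phi_{m-j}(\phi_j(y_0)),\qquad\tilde Z_m=\Phi_{m,0}Z_0+\sum_{j=1}^m\Phi_{m,j}W_j .
\]
Note that $Z_0$ and the $\Phi_{m,j}$ are $\cF_{n_0}$-measurable.

\begin{lem}\label{lem:noise}
Suppose $|S|\ge3$. The following holds w.h.p. If $1-2r^2\le V(y_0)\le1-r^2/2$, and if $U^i_{n_0+m}\ge\rho_i/2$ on $\BB(x,K)$ for all $i\in S$ and $0\le m<K$, then
\[
\max_{m\le K}|\tilde Z_m-\Phi_{m,0}Z_0|\le K\sqrt\eta/r\qquad\text{and}\qquad\sum_{m=0}^K|\tilde Z_m|^2\ge K^{5/2}\eta .
\]
\end{lem}

\begin{proof}
Condition on $\cF_{n_0}$, and suppose that the hypothesis on $V(y_0)$ holds. The first bound follows from Lemma \ref{lem:shear}(a) and Burkholder's inequality.

For the second, whenever the hypothesis on $U_{n_0+j-1}$ fails, replace $W_j$ by an independent isotropic Gaussian vector of variance $\eta/K$. This changes nothing on the event in question. Every unit linear form on the tangent space of $\Sigma_S$ takes the form $\alpha\cdot z$, where $\alpha_i-\alpha_{i'}\ge c$ for some $i,i'\in S$. So Proposition \ref{prop:step}(c) and Lemma \ref{lem:shear}(b) give
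\[
\EE\big(|\Phi_{m,j}W_j|^2\,\big|\,\text{past}\big)\ge c\|\Phi_{m,j}\|^2\eta/K\ge c(m-j)^2r^4\eta/K .
\]

Divide $[1,K]$ into at least $K^{0.05}/2$ blocks of length $K'=\lfloor K^{0.95}\rfloor$. Consider one block and condition on everything before it. Write the vector $\mathbf Z=(\tilde Z_m)$, with $m$ in the block, as its conditional mean plus a remainder $\mathbf Z'$. Let $\mathsf s^2=K'^4r^4\eta/K$, which is of order $K^{2.76}\eta$. By orthogonality and the last display, $\EE|\mathbf Z'|^2\ge c\mathsf s^2$. By Lemma \ref{lem:shear}(a) and Burkholder's inequality, $|\mathbf Z'|\prec\mathsf s$. Hence
\[
\EE|\mathbf Z|^2\ge c\mathsf s^2,\qquad\EE|\mathbf Z|^4\le r^{-1}(\EE|\mathbf Z|^2)^2 .
\]
By the Paley--Zygmund inequality, $|\mathbf Z|^2\ge K^{5/2}\eta$ with conditional probability at least $r/4$. The probability that this fails in every block is at most $\exp(-K^{0.04}/8)$.
\end{proof}

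\subsection{The barrier}

\begin{proof}[Proof of Proposition \ref{prop:spread}]
We work on the event where \eqref{small} holds, and where the conclusion of Lemma \ref{lem:noise} holds for all $n\le2T$, all $x$ in the net, and both coordinate directions. The rest of the argument is deterministic.

Put $\ell_*=K^{10}$ and $\lambda=\mu/(2\ell_*)$. Define an increasing $C^1$ function $\Psi$ by
\[
\Psi(\ell)=\begin{cases}v+\mu\log(\ell/L),&\ell\ge\ell_*,\\ \Psi(\ell_*)+2(e^{\lambda(\ell-\ell_*)}-1),&\ell\le\ell_*,\end{cases}
\]
and let
\[
\ell_n(x)=\frac{L^2/2+n-|x|^2}{L},\qquad\psi_n(x)=\Psi(\ell_n(x)),\qquad\Delta_n=\tilde V_n-\psi_n .
\]
For $n\le2T$ and $|x|\le6L$ we have $\ell_n\le24L$, $|\nabla\ell_n|\le C$ and $|\nabla^2\ell_n|+|\partial_n\ell_n|\le C/L$. Note also that $\mu\log L=o(r^2)$.

We will show that $\Delta_n\ge0$ on $\BB(0,6L)$ for all $n\le2T$. This is enough. Indeed, $\ell_n\ge2L$ on $\BB(0,3L)$ for $n\ge T$, and there $V(U_n)\ge v+\mu\log2-\sqrt\eta/r$.

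If $\ell_n(x)\le-L/2$, then $\psi_n(x)\le-1/2$, so $\Delta_n(x)\ge1/4$. This covers $|x|\ge5L$ at all times, and $|x|\ge L$ at time $0$. Since $\xi_0$ is good at $0$ and $\ell_0\le L/2$, we have $\Delta_0\ge\mu/2$ everywhere. As $\Psi'\le2\lambda$, \eqref{crude} shows that this lower bound decreases by at most $C\lambda$ per step. So $\Delta_n\ge\mu/4$ for $n\le2K$.

Suppose that $\Delta_n(x)<\eta$ at some point $x$ of the net for some $n\le2T$, and take the first such $n$. Then $n>2K$ and $|x|\le5L$. By the Lipschitz bounds, $\Delta_m\ge0$ on $\BB(0,6L)$ for all $m<n$. A contradiction will therefore complete the proof. Write $\ell=\ell_n(x)$.

\medskip\noindent\emph{Case 1: $\ell\le\ell_*/2$.}
Here $|x|\ge L/2$, and within distance $K$ of $x$ the barrier is given by the exponential formula. Since $\psi_n(x)\ge-1/4$, we have $e^{\lambda(\ell-\ell_*)}\ge1/4$. Moreover,
\[
\ell_{n-1}(x+z)-\ell=-(1+2x\cdot z+|z|^2)/L .
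\]
Expanding the exponential to second order gives $P_1\psi_{n-1}(x)-\psi_n(x)\ge c\lambda^2-C\lambda/L$. But $\lambda^2$ is of order $K^{-20.2}$, which is much larger than $\eta^b$ and $\lambda/L$. So \eqref{crude} gives $\Delta_n(x)>\eta$, a contradiction.

\medskip\noindent\emph{Case 2: $\ell>\ell_*/2$.}
Put
\[
\beta=\ell^{-2}+\eta/r^2,\qquad\text{so that}\quad\beta\le5K^{-20}.
\]
Consider the window of times in $[n_0,n]$, where $n_0=n-2K$, and of points within $2K$ of $x$. In this window $\ell_m(y)=\ell+O(K)$. Hence
\begin{equation}\label{window}
\psi=v+o(r^2),\qquad\Psi'\asymp\mu/\ell,\qquad|\partial_m\psi|+|\nabla^2\psi|\le C\ell^{-2}.
\end{equation}
In particular $V(U_m)\ge1-2r^2$ in the window before time $n$. We proceed in four steps.

\medskip\noindent\emph{Step 1. The dissipation is small.}
By \eqref{fine} and \eqref{window}, $\Delta_{m+1}\ge P_1\Delta_m+cD[U_m]-C\beta$ on $\BB(x,K)$ for $n_0\le m<n$. Put $d_m=P_{2K-m-1}D[U_{n_0+m}](x)$. Iterating, and using $\Delta_n(x)<\eta$ and $\Delta_{n_0}\ge0$, we get
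\begin{equation}\label{contact}
\bE|\Delta_{n_0}(B_{2K})|+\sum_{m=0}^{2K-1}d_m\le CK\beta .
\end{equation}
Apply the Efron--Stein inequality to the unit time increments of $B$. It gives, for $m\le K$,
\begin{equation}\label{theta}
\Theta_m:=\bE|\hat Y_m-y_m|^2+\bE\mathsf o(Y_m)\le2Kd_m\le CK^2\beta .
\end{equation}
By the Cauchy--Schwarz inequality $|Z_m|^2\le C\Theta_m$, so
\begin{equation}\label{Zsmall}
\sum_{m=0}^K|Z_m|^2\le CK^2\beta .
\end{equation}

The point $y_0$ is close to $\rho$. So for every $u\in\Sigma$,
\begin{equation}\label{taylor}
V(u)=V(y_0)+\nabla V(y_0)\cdot(\hat u-y_0)+O(|\hat u-y_0|^2+\mathsf o(u)).
\end{equation}
Take $u=Y_0$ and average. Since $V(U_{n_0})=\psi_{n_0}+X_{n_0}+\Delta_{n_0}$, we find that $V(y_0)=v+o(r^2)$. If $|S|=1$ this is already a contradiction, because then $y_0=\rho$. So assume $|S|\ge3$. The hypotheses of Lemma \ref{lem:noise} are then satisfied.

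\medskip\noindent\emph{Step 2. Linearization.}
By Proposition \ref{prop:step}(a) and Lemma \ref{lem:diss}(a),
\[
\hat U_{m+1}=\phi_1(P_1\hat U_m)+\hat\zeta_{m+1}+O(D[U_m]+\eta/r).
\]
Use this at time $n_0+m$, evaluate it at $B_{2K-m-1}$, and expand $\phi_1$ about $y_m$. Then average, first without and then with the weight $\chi$. We have $\bE\chi=0$, and $|\chi|\le1/r$ outside a negligible event. For $m<K$ the Markov property gives $\bE[\chi\,P_1\hat U_{n_0+m}(B_{2K-m-1})]=Z_m$. Using \eqref{small} and \eqref{theta}, we obtain
\[
y_{m+1}=\phi_1(y_m)+O(\sqrt\beta),\qquad Z_{m+1}=D\phi_1(y_m)Z_m+W_{m+1}+O(K^3\beta).
\]
The first relation keeps $y_m$ in the convex set $\{V\ge1-3r^2\}$. On this set Lemma \ref{lem:shear}(a) bounds the Lipschitz constant of the flow by $CK$. Hence $|y_m-\phi_m(y_0)|\le CK^2\sqrt\beta$. Since $|Z_m|\le CK\sqrt\beta$, we may replace $y_m$ by $\phi_m(y_0)$ in the second relation. Summing the errors gives $|Z_m-\tilde Z_m|\le CK^5\beta$. As $\beta\le5K^{-20}$, \eqref{Zsmall} yields
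\begin{equation}\label{upper}
\sum_{m=0}^K|\tilde Z_m|^2\le CK^2\beta .
\end{equation}

\medskip\noindent\emph{Step 3. The contact point is not on the flat part of the barrier.}
By Lemma \ref{lem:noise} and \eqref{upper}, $\beta\ge cK^{1/2}\eta$. Since $r^{-2}=K^{0.02}$, this forces
\begin{equation}\label{steep}
\eta\le CK^{-1/2}\ell^{-2},\qquad\beta\le2\ell^{-2}.
\end{equation}
In particular $\ell\le CK^{-1/4}L$, so $|x|\ge L/2$. By \eqref{window} we can choose the direction $e$ so that $|e\cdot\nabla\psi_{n_0}(x)|\ge c\mu/\ell$.

\medskip\noindent\emph{Step 4. Nor is it on the steep part.}
Multiply \eqref{taylor}, with $u=Y_0$, by $\chi$ and average. By \eqref{small}, \eqref{window}, \eqref{contact} and \eqref{theta},
\[
\nabla V(y_0)\cdot Z_0=\sigma^2\sqrt K\,e\cdot\nabla\psi_{n_0}(x)+O(K^3\beta+\sqrt\eta/r).
\]
The main term has size at least $cK^{0.4}/\ell$, and by \eqref{steep} the error is $o(1/\ell)$. So Lemma \ref{lem:shear}(c) gives
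\[
\sum_{m=0}^K|\Phi_{m,0}Z_0|^2\ge cK^{2.8}\ell^{-2}.
\]
On the other hand, by Lemma \ref{lem:noise} and \eqref{steep},
\[
\sum_{m=0}^K|\tilde Z_m-\Phi_{m,0}Z_0|^2\le CK^{3.02}\eta\le CK^{2.52}\ell^{-2}.
\]
Therefore $\sum_m|\tilde Z_m|^2\ge cK^{2.8}\ell^{-2}$. This contradicts \eqref{upper} and \eqref{steep}.
\end{proof}

\begin{cor}\label{cor:spread}
Suppose that $\xi_0$ is good at $0$.

\noindent(a) W.h.p.\ $V(U_n)\ge v+\mu/2$ on $\BB(0,Ln/(2T))$ for all integers $n\in[T,\eta^{-20}]$.

\noindent(b) For each real $t\in[2T,\eta^{-20}]$, w.h.p.\ $|U_t-\rho|\le Cr$ on $\BB(0,Lt/(4T))$.
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:spread} at integer times, with centers in a net of mesh $L/2$. By induction on $j$, its conclusion holds on $\BB(0,(j+1)L)$ for all $n\in[jT,2jT]$. Only polynomially many applications are needed, so (a) follows. For (b), use (a) at time $\lfloor t\rfloor$, then \eqref{lip} with $u'\equiv\rho$, and Proposition \ref{prop:step}(a) on a fine net.
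\end{proof}

\section{The Block Construction}\label{sec:block}

\subsection{Dying out}

Put $T_1=\lceil\eta^{-4}\rceil$ and $R=\eta^{-6}$. A region is \emph{clean} if it contains no type outside $S$. We use the weight $\varpi(y)=\exp(-\lambda_0\sqrt{1+|y|^2})$, where $\lambda_0$ is a small constant. It satisfies $|\cL\varpi|\le C\lambda_0\varpi$, with $C$ independent of $\lambda_0$. Note that $N\le e^{2/\eta}$.

\begin{lem}\label{lem:clean}
If $\xi_0$ is good at $0$, then w.h.p.\ $\BB(0,\eta^{-2})$ is clean throughout $[T_1,2T_1]$.
\end{lem}

\begin{proof}
Let $O_t=\sum_y\varpi(y)\,\mathsf o(\xi_t(y))$, so that $O_t\le CN$. By \eqref{assume} and \eqref{sde}, the drift of $O_t$ is at most $C\eta^{-1}O_t$. Hence $e^{-Ct/\eta}O_t$ is a supermartingale.

By (R1) there is a $c_0>0$ such that $F_j(u)\le-c_0u_j$ for $j\notin S$ and $|u-\rho|\le2c_0$. Put $\theta=1/T_1$. We claim that for any initial state with $|U_0-\rho|\le c_0$ on $\BB(0,\eta^{-3})$,
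\begin{equation}\label{decay}
\EE O_\theta\le(1-c\theta)O_0+e^{-c\eta^{-3}}.
\end{equation}
For $s\le\theta$ we have $\EE O_s\le2O_0$. The times $s\le\tau$ add at most $C\tau\eta^{-1}O_0=o(\theta)O_0$. For $\tau\le s\le\theta$, the field $P_s\xi_0=P_{s-\tau}U_0$ is within $2c_0$ of $\rho$ on $\BB(0,\eta^{-3}/2)$. So Lemma \ref{lem:local}, applied to $g_j^w$ for $j\notin S$, gives
\[
\frac d{ds}\EE O_s\le\big(C\lambda_0-c_0/2+C\eta\log(1/\eta)\big)O_0+CNe^{-\lambda_0\eta^{-3}/3}.
\]
For small $\lambda_0$ this proves \eqref{decay}.

By Corollary \ref{cor:spread}(b), w.h.p.\ the hypothesis of \eqref{decay} holds at every multiple of $\theta$ in $[T_1/2,2T_1]$. Kill the process at the first such time at which it fails, and iterate \eqref{decay}. For the killed process, $\EE O_t\le e^{-c\eta^{-3}}$ at every multiple of $\theta$ in $[T_1,2T_1]$. If $\BB(0,\eta^{-2})$ is not clean at time $t$, then $O_t\ge e^{-2\eta^{-2}}$. The maximal inequality for supermartingales, applied on each interval of length $\theta$, completes the proof.
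\end{proof}

\subsection{Localization}

\begin{lem}\label{lem:block}
For each $\xi_0$ that is good at $0$, there is an event $\mathsf G(\xi_0)$ that holds w.h.p.\ and depends only on the rings, and their marks, in $\BB(0,R)\times[0,2T_1]$. On this event, $\xi_{T_1}$ is good at every point of $\BB(0,\eta^{-2}/2)$, and $\BB(0,\eta^{-2})$ is clean throughout $[T_1,2T_1]$.
\end{lem}

\begin{proof}
We follow the set $I_t$ of sites that may have been influenced from outside. All sites outside $\BB(0,R)$ belong to $I_t$ at all times, and at time $0$ no other site does. After an ordinary ring at a site $y\in\BB(0,R)$, that site belongs to $I$ if and only if the site it copied did. After a special ring, it belongs to $I$ if and only if $y+\vep\cN$ met $I$.

Let $O'_t=\sum_{y\in I_t}\varpi(y)$. Its drift is at most $C\eta^{-1}O'_t+NO'_0$, and $O'_0\le CNe^{-\lambda_0R/2}$. So $e^{-Ct/\eta}(O'_t+NO'_0)$ is a supermartingale, and
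\[
\PP\big(I_t\text{ meets }\BB(0,R/5)\text{ for some }t\le2T_1\big)\le CN^2e^{CT_1/\eta-\lambda_0R/4}.
\]
This is smaller than any power of $\eta$.

Let $\xi'$ be the process that starts from $\xi_0$ and uses only the rings in $\BB(0,R)$. It agrees with $\xi$ off $I_t$. Let $\mathsf G(\xi_0)$ be the event that the following all hold:
\begin{itemize}
\item $I_t$ misses $\BB(0,R/5)$ for $t\le2T_1$;
\item $V(P_\tau\xi'_{T_1})\ge v+\mu/3$ on $\BB(0,\eta^{-2})$;
\item $\BB(0,\eta^{-2})$ is clean for $\xi'$ throughout $[T_1,2T_1]$.
\end{itemize}
When the first of these holds, $P_\tau\xi_{T_1}$ and $P_\tau\xi'_{T_1}$ differ by $o(\mu)$ on $\BB(0,\eta^{-2})$. The lemma now follows from Corollary \ref{cor:spread}(a) and Lemma \ref{lem:clean}.
\end{proof}

Let $\Lambda$ be a square sublattice of $\vep\Z^2$ with spacing in $[1,2]$. Call $(x,m)\in\Lambda\times\Z_+$ \emph{faulty} if $\xi_{mT_1}$ is good at $x$, but the translate to $(x,mT_1)$ of the event in Lemma \ref{lem:block} fails.

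The range of dependence is long, so we pass to a coarser lattice. Let $R_1\in[R,2R]$ be a multiple of the spacing of $\Lambda$. Put
\[
T_2=\lceil20R\rceil T_1,\qquad Q_z=R_1z+[-R_1/2,R_1/2]^2\quad(z\in\Z^2).
\]
Call $(z,n)\in\Z^2\times\Z_+$ \emph{closed} if there is a faulty $(x,m)$ with $|x-R_1z|\le20R$ and $nT_2\le mT_1\le(n+10)T_2$. Otherwise call it \emph{open}. Call $(z,n)$ \emph{wet} if $\xi_{nT_2}$ is good at $R_1z$. Repeated use of Lemma \ref{lem:block} shows that if $(z,n)$ is wet and open, then
\begin{equation}\label{blockprop}
\begin{split}
&(z',n')\text{ is wet whenever }|z'-z|_\infty\le2\text{ and }1\le n'-n\le3,\\
&Q_z\text{ is clean throughout }[(n+1)T_2,(n+10)T_2].
\end{split}
\end{equation}
We claim that for small $w$, any initial state and any finite set $\Gamma\subset\Z^2\times\Z_+$,
\begin{equation}\label{peierls}
\PP(\text{all sites of $\Gamma$ are closed})\le\eta^{|\Gamma|}.
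\end{equation}
To see this, choose $m'\ge10^{-6}|\Gamma|$ sites of $\Gamma$ at mutual $\ell^\infty$ distance at least $50$. There are at most $\eta^{-Cm'}$ ways to choose a faulty pair $(x,m)$ for each of them. At least half of the chosen pairs have the same parity of $m$. Any two of these either use disjoint time intervals, or start at the same time and use disjoint discs. By successive conditioning, they are all faulty with probability at most $\theta_w^{m'/2}$, where $\theta_w$ is smaller than any power of $\eta$. This proves \eqref{peierls}.

\subsection{A percolation result}

The next lemma is the Lipschitz percolation theorem of \cite{DDGHS}. We include its proof to show that \eqref{peierls} can be used in place of independence.

\begin{lem}\label{lem:lipschitz}
Let $d\in\{1,2\}$. Suppose that the sites of $\Z^d\times\Z_+$ are declared open or closed in a random way satisfying \eqref{peierls}, with $\eta$ small. Then there is a.s.\ a function $\mathsf f:\Z^d\to\Z_+$ such that every $(z,\mathsf f(z))$ is open, and $|\mathsf f(z)-\mathsf f(z')|\le1$ for nearest neighbors $z,z'$. Moreover $\PP(\mathsf f(z)>0)\le C\eta$ for each $z$.
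\end{lem}

\begin{proof}
Consider self-avoiding paths that start at height $0$. A path may step from $(z,h)$ to $(z,h+1)$ if $(z,h)$ is closed. It may step from $(z,h)$ to $(z',h-1)$ if $h\ge1$ and $z'$ is a neighbor of $z$. Let $\mathsf f(z)$ be the greatest height that can be reached above $z$. A path that ends at $(z,h)$ and has $j$ downward steps has $j+h$ upward steps, from distinct closed sites. So $(z,h)$ is reached with probability at most $\sum_j5^{2j+h}\eta^{j+h}\le C(5\eta)^h$. Thus $\mathsf f$ is finite and has the stated tail. The other two properties follow from maximality.
\end{proof}

\section{Proofs of Theorems \ref{thm:exist} and \ref{thm:nonexist}}\label{sec:proofs}

\begin{lem}\label{lem:fromgood}
Suppose that $\xi_0$ is good at some site.

\noindent(a) With probability at least $1-C\eta$, every bounded region is clean at all large times.

\noindent(b) $\limsup_{t\to\infty}\EE|U_t(x)-\rho|\le Cr$ for every $x$.
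\end{lem}

\begin{proof}
By translation we may assume that $(0,0)$ is wet.

(a) Apply Lemma \ref{lem:lipschitz} with $d=2$, letting $(z,h)$ stand for the site $(z,2|z|_1+h)$. Put $n(z)=2|z|_1+\mathsf f(z)$, and suppose that $\mathsf f(0)=0$. If $z'$ is a neighbor of $z$ with $|z'|_1=|z|_1+1$, then $n(z')-n(z)\in\{1,2,3\}$. By \eqref{blockprop} and induction, every $(z,n(z))$ is wet and open. So $Q_z$ is clean throughout $[(n(z)+1)T_2,(n(z)+10)T_2]$.

We claim that each $Q_z$ remains clean at all times after $(n(z)+1)T_2$. Only finitely many cells are concerned up to any given time. So if the claim fails, there is a first time $t$ and a cell $Q_z$ at which it does, and $t>(n(z)+10)T_2$. There is no mutation, so just before time $t$ a type outside $S$ was present in $Q_z$ or in one of the eight adjacent cells $Q_{z'}$. But $n(z')\le n(z)+6$, so these cells were clean. This contradiction proves (a).

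(b) Let $x\in Q_z$. Choose $z(m)$, $m\ge0$, with $z(0)=0$, with $|z(m+1)-z(m)|_\infty\le1$, and with $z(m)=z$ for large $m$. Apply Lemma \ref{lem:lipschitz} with $d=1$, letting $(m,h)$ stand for the site $(z(m)+(h,0),m)$ when $m\ge0$, and declaring it open when $m<0$. If $n$ is large and $\mathsf f(0)=\mathsf f(n)=0$, then \eqref{blockprop} shows that $(z,n)$ is wet. This has probability at least $1-C\eta$. Corollary \ref{cor:spread}(b) then gives $\EE|U_t(x)-\rho|\le Cr$ for $t\in[(n+1)T_2,(n+2)T_2]$.
\end{proof}

\begin{lem}\label{lem:seed}
Under either hypothesis of Theorem \ref{thm:nonexist}, there are a.s.\ infinitely many integers $n$ such that $\xi_n$ is good at some site.
\end{lem}

\begin{proof}
Here $w$ is fixed. There is a pattern of types from $S$ on a large square which makes a configuration good at the center of the square, whatever lies outside. By \eqref{heat}, a typical sample from the product measure with density $\rho$ will do.

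If all types in $S$ are present, this pattern can be produced by a finite sequence of voter moves. To see this, choose a site of each type in $S$ and a vector $e$ with $p(e)>0$. Taking these sites in decreasing order of $x\cdot e$, copy each type along the ray in direction $e$, going much less far each time. This gives one source of each type, and we can arrange that the sources are far from each other and from the square. Now fill the sites of the square in increasing order of $x\cdot e$. For each site, copy the required type from its source along a path of $p$-steps that enters the square along the ray from that site in direction $e$. The path can be chosen to avoid the other sources and the sites already filled.

Suppose $\xi_0$ is rich, and fix $n\ge1$. Near each square of side $D$ that contains all types in $S$, ask that the only rings before time $n$ in a bounded region be ordinary ones that perform these moves. This has probability bounded away from zero, and the events for distant squares are independent. So a.s.\ $\xi_n$ is good at some site.

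Suppose instead that the process is stationary, with all types in $S$ present. From almost every initial state there is a positive probability that $\xi_1$ is good at some site. By the Poincar\'e recurrence theorem, there is then a positive probability that this happens at infinitely many integer times. The latter event is shift invariant, so for a stationary Markov chain it is a.s.\ determined by $\xi_0$. Hence it has probability one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonexist}]
Let $\mathsf E$ be the event that every bounded region is clean at all large times. By Lemmas \ref{lem:seed} and \ref{lem:fromgood}(a), a.s.\ $\PP(\mathsf E|\cF_n)\ge1/2$ for infinitely many $n$. L\'evy's zero-one law gives $\PP(\mathsf E)=1$. So the types outside $S$ die out.

Next, apply the strong Markov property at the first integer time at which the configuration is good at some site. Lemma \ref{lem:fromgood}(b) and bounded convergence give
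\begin{equation}\label{final}
\limsup_{t\to\infty}\EE|U_t(x)-\rho|\le Cr\qquad\text{for every }x.
\end{equation}
By \eqref{sde}, $\EE\xi_{t+\tau}(x)=\EE U_t(x)+O(\tau/\eta)$. Since $r$ and $\tau/\eta$ tend to $0$ with $w$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Start from the product measure with density $\rho$, and let $\nu$ be a limit point of the Ces\`aro averages of the law of $\xi_t$. Then $\nu$ is stationary \cite[Proposition I.1.8]{Lig} and translation invariant, and it contains no type outside $S$. The map $\xi\mapsto P_\tau\xi(0)$ is continuous, so \eqref{final} gives
\[
\int|P_\tau\xi(0)-\rho|\,d\nu\le Cr .
\]
Thus, for small $w$, the event that all types in $S$ are present has positive $\nu$-probability. The complement of this event is absorbing, so $\nu$ conditioned on it is again stationary and translation invariant. Under a translation invariant law, a type that is present a.s.\ occupies infinitely many sites.
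\end{proof}

\end{document}
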